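\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\T}{\mathsf T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title[Dimension reduction below $d\log d$]{Sub-Gaussian Rotations and
Optimal Dimension Reduction Below $d\log d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all $m\le d$, we construct a random matrix $\Phi\in\R^{m\times d}$ that
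can be applied to a vector with
\[
O\bigl(d\sqrt{\log m}\bigr)
\]
arithmetic operations and that, up to a universal constant in the exponent,
concentrates Euclidean norms as well as a Gaussian matrix. This gives
Johnson--Lindenstrauss embeddings into dimension $O(\eps^{-2}\log N)$ with
$o(d\log d)$ operations, for every number of points $N$ and every distortion
$\eps$. The same matrix has the restricted isometry property with the Gaussian
number of rows at every sparsity, and satisfies Gordon's embedding theorem for
arbitrary sets with no logarithmic loss. The proof shows that twelve
Walsh--Hadamard transforms, together with operations on very small blocks,
reproduce the tails of the bilinear forms of a uniformly random rotation. We
then use the recent $O(n\sqrt{\log n})$ circuits for that transform. Finally,
we prove that $\Omega(\sqrt{\log d})$ sparse factors are necessary when
$m\asymp d$ and the factors have bounded norm.
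\end{abstract}

\maketitle

\section{Introduction}

By the Johnson--Lindenstrauss lemma \cite{JL}, any $N$ points of $\R^d$ can be
mapped with distortion $1+\eps$ into dimension
\[
m\asymp\eps^{-2}\log N,
\]
and in general this order cannot be improved \cite{LN}. A Gaussian matrix does
this with $O(md)$ operations per point. Since the work of Ailon and Chazelle
\cite{AC}, the goal has been to keep this dimension while lowering the cost to
$O(d\log d)$, the cost of the fast Fourier transform.

Earlier constructions reach that goal when $N$ is not too large. Ailon and
Liberty \cite{AL09} use $O(d\log m)$ operations for $m\le d^{1/2-\delta}$.
Jain, Pillai, Sah, Sawhney, and Smith \cite{JPSSS} use $O(d\log d)$ operations
for $\log N\lesssim\eps\sqrt d$, up to logarithmic factors; see also
\cite{BK,PSV}. Ailon and Rauhut \cite{AR} obtain fast restricted isometries
with the optimal number of rows for sparsities up to about $\sqrt d$. The
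methods of \cite{AL13,KW,ORS} have no such restriction, but they lose powers of
$\log d$ in the dimension.

Our starting point is the paper of Chiclana \cite{Ch}. It shows that a random
signed permutation placed between two orthogonal matrices improves their
coherence, and it derives embeddings of optimal dimension under an
admissibility condition that forces $\log N\lesssim\eps^{2/3}d^{1/3}$. It also
exhibits an obstruction to going further with the two parameters used there.

We remove the restriction on $N$ and at the same time go below $d\log d$.

\begin{theorem}\label{thm:main}
There are universal constants $c,C>0$ such that, for all $1\le m\le d$, there
is a random matrix $\Phi\in\R^{m\times d}$ with the following properties.
\begin{enumerate}
\item Every realization of $\Phi$ is a product of at most $C\sqrt{\log(2m)}$
matrices that have at most $Cd\sqrt{\log(2m)}$ nonzero entries in total.
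\item For every $x\in\mathbb S^{d-1}$ and every $t\ge0$,
\begin{equation}\label{eq:main}
\Pp\bigl\{\,\bigl|\norm{\Phi x}_2-1\bigr|\ge t\,\bigr\}\le 2e^{-cmt^2}.
\end{equation}
\end{enumerate}
\end{theorem}

Each nonzero entry accounts for one multiplication and at most one addition. A
union bound over the pairwise differences therefore gives the following.

\begin{corollary}\label{cor:JL}
Let $X\subseteq\R^d$ with $|X|=N$, let $0<\eps<1$ and $0<\eta<1/2$, and let
$C\eps^{-2}\log(N/\eta)\le m\le d$. With probability at least $1-\eta$,
\[
(1-\eps)\norm{x-y}_2\le\norm{\Phi x-\Phi y}_2\le(1+\eps)\norm{x-y}_2
\qquad\text{for all }x,y\in X.
\]
Each image $\Phi x$ is computed with $O(d\sqrt{\log m})$ arithmetic operations.
\end{corollary}

For infinite sets, $\Phi$ matches Gordon's theorem for Gaussian matrices
\cite{Go} up to a constant. Write $w(X)=\E\sup_{x\in X}\langle g,x\rangle$ for
the Gaussian width of $X$.

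\begin{theorem}\label{thm:gordon}
Let $X\subseteq\mathbb S^{d-1}$, let $0<\eps<1$ and $0<\eta<1/2$, and suppose
that
\[
C\eps^{-2}\bigl(w(X)^2+\log(1/\eta)\bigr)\le m\le d.
\]
Then, with probability at least $1-\eta$, the matrix of
Theorem~\ref{thm:main} satisfies
$\sup_{x\in X}\bigl|\norm{\Phi x}_2-1\bigr|\le\eps$.
\end{theorem}

In particular, $O(\eps^{-2}s\log(ed/s))$ rows give the restricted isometry
property of order $s$, for every $s$.

These results follow from a statement about square matrices.

\begin{definition}
Let $K\ge1$. A random matrix $U\in O(n)$ is a \emph{$K$-sub-Gaussian rotation}
if
\[
\E\exp\langle u,Uv\rangle\le
\exp\Bigl(\frac{K^2\norm u_2^2\norm v_2^2}{2n}\Bigr)
\qquad\text{for all }u,v\in\R^n.
\]
\end{definition}

A Haar matrix has this property with $K=1$. The bilinear estimate of
\cite[Section~3]{Ch} has the same form, but holds only in a range determined
by the $\ell_\infty$ norms of the transformed vectors. Here the range is
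unrestricted.

\begin{theorem}\label{thm:rotation}
There are universal constants $K,C$ such that, for every power of two $n$,
there is a $K$-sub-Gaussian rotation $U\in O(n)$ each of whose realizations is
a product of at most $C\sqrt{\log(2n)}$ matrices with at most
$Cn\sqrt{\log(2n)}$ nonzero entries in total.
\end{theorem}

The exponent $1/2$ comes from work of others. After OpenAI's power saving for
the discrete Fourier transform \cite{OAI}, Alman showed that the
Walsh--Hadamard transform of order $n$ can be computed with $O(n\sqrt{\log n})$
operations, matching a lower bound of OpenAI. We use the layered version due to
Ye \cite{Ye}, whose Section~14.3 recounts this history. Inserting these
circuits into the earlier constructions removes neither their restrictions on
$N$ nor their losses in the dimension. Our contribution is a reduction that
needs only a bounded number of transforms, for all values of the parameters.

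Its main step is an amplification principle in the spirit of \cite{Ch}. Let $H$
be the normalized Walsh--Hadamard matrix and consider
\[
G=HRD_\xi H,
\]
where $D_\xi$ is a Rademacher diagonal and $R$ is a block-diagonal random
rotation with blocks of polylogarithmic size. We show that \emph{every}
$s\times s$ submatrix of $G$ has norm $O((s/n)^{1/5})$, simultaneously for all
$s$. The bound contains no factor of $\log n$, so it is informative for $s$ up
to a constant fraction of $n$. Six copies of such a matrix or its transpose,
separated by random signs, form a sub-Gaussian rotation. The blocks of $R$ only
need to be sub-Gaussian rotations themselves, so the same construction makes
them cheap.

\begin{remark}\label{rem:scope}
We count exact arithmetic operations with precomputed real coefficients. The
constants are large, and we make no claim about numerical stability. We also do
not prove that $d\sqrt{\log d}$ operations are necessary when $m\asymp d$.
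Section~\ref{sec:limit} shows that $\Omega(\sqrt{\log d})$ factors are then
necessary if they have bounded norm, but we do not know whether the factors in
Theorem~\ref{thm:main} can be chosen with bounded norm.
\end{remark}

Section~\ref{sec:prelim} fixes notation and states the results that we quote.
Section~\ref{sec:amplify} proves the amplification principle, and
Section~\ref{sec:rotation} uses it to prove Theorem~\ref{thm:rotation}.
Theorems~\ref{thm:main} and~\ref{thm:gordon} are proved in
Sections~\ref{sec:finite} and~\ref{sec:infinite}. Section~\ref{sec:limit}
contains the lower bound.

\section{Notation and preliminary results}\label{sec:prelim}

\subsection{Notation}

The letters $c,C$ denote positive universal constants that may change from line
to line. We write $\norm M$ and $\norm M_F$ for the operator and Frobenius
norms, and $D_\xi$ for the diagonal matrix of a Rademacher vector $\xi$. For
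$x\in\R^n$, $M\in\R^{n\times n}$, and an integer $1\le s\le n$, set
\[
\norm x_{(s)}=\max_{|S|\le s}\norm{x_S}_2,\qquad
\norm M_{(s)}=\max_{|S|,|T|\le s}\norm{M_{S,T}},\qquad
\rho(s)=\sqrt{\frac sn\log\frac{en}s}.
\]
Thus $\norm M_{(1)}$ is the coherence of $M$.

Let $\cost(M)$ be the least integer $L$ such that $M$ is a product of at most
$L$ matrices, not necessarily square, with at most $Ln$ nonzero entries in
total. This quantity is at most $n$, is unchanged by transposition, and is
subadditive under products. For blocks of equal size, padding with identity
factors shows that
\begin{equation}\label{eq:sum}
\cost(M_1\oplus\dots\oplus M_J)\le2\max_j\cost(M_j).
\end{equation}

A real random variable $Z$ is \emph{$\sigma$-sub-Gaussian} if
$\E e^{\lambda Z}\le e^{\lambda^2\sigma^2/2}$ for all $\lambda\in\R$. It is
then centered, and $\Pp\{Z\ge\sigma u\}\le e^{-u^2/2}$. The parameters add
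under arbitrary sums, and their squares add under independent sums. Conversely,
a centered variable with $\Pp\{|Z|>\sigma\sqrt k\}\le14e^{-k}$ for all integers
$k\ge1$ is $C\sigma$-sub-Gaussian; see \cite[Chapter~2]{Ve}.

If $U\in O(n)$ is Haar distributed and $u,v$ are unit vectors, then
\[
\E\langle u,Uv\rangle^{2q}=\frac{(2q-1)!!}{n(n+2)\cdots(n+2q-2)}
\le\frac{(2q-1)!!}{n^q},
\]
and the odd moments vanish. Hence $U$ is a $1$-sub-Gaussian rotation.

\subsection{Fast transforms and suprema of random processes}

For a power of two $n$, let $H\in O(n)$ be the normalized Walsh--Hadamard
matrix. It is symmetric, with entries $\pm n^{-1/2}$. The next statement is
\cite[Theorem~14.1]{Ye} with $\lfloor\sqrt{\log_2n}\rfloor+1$ layers.

\begin{theorem}[Alman; Ye]\label{thm:AY}
$\cost(H)\le C\sqrt{\log(2n)}$.
\end{theorem}

We use two forms of the majorizing measure theorem; see \cite[Chapter~2]{Ta} or
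\cite[Chapter~8]{Ve}.

\begin{lemma}[Talagrand]\label{lem:tal}
\textup{(a)} Let $(Z_a)_{a\in A}$ be a centered separable process and let
$\varphi:A\to\R^q$. If $Z_a-Z_{a'}$ is
$\norm{\varphi(a)-\varphi(a')}_2$-sub-Gaussian for all $a,a'$, then
$\E\sup_aZ_a\le Cw(\varphi(A))$.

\textup{(b)} Every finite $X\subseteq\R^q$ has subsets $X_j$, $j\ge0$, with
$|X_j|\le2^{2^j}$ and
\[
\sup_{x\in X}\sum_{j\ge0}2^{j/2}\operatorname{dist}(x,X_j)\le Cw(X).
\]
\end{lemma}

The following inequality is due to Rudelson and Vershynin \cite{RV}; see also
\cite[Lemma~12.36]{FR}.

\begin{lemma}\label{lem:RV}
Let $Y_1,\dots,Y_n\in\R^{2n}$ satisfy $\norm{Y_i}_\infty\le\alpha$, and let
$1\le r\le n$. Then
\[
\E\max_{|T|\le r}\Bigl\lVert\sum_{i}\xi_i(Y_iY_i^\T)_{T,T}\Bigr\rVert
\le C\alpha\sqrt r\,\log^2(en)\,
\Bigl\lVert\sum_iY_iY_i^\T\Bigr\rVert^{1/2}.
\]
\end{lemma}

We also use Gaussian concentration: if $f$ is $L$-Lipschitz and $g$ is a
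standard Gaussian vector, then $\Pp\{f(g)>\E f(g)+Lu\}\le e^{-u^2/2}$. The last
preliminary is a standard net estimate.

\begin{lemma}\label{lem:top}
Let $Z\in\R^n$ be a random vector such that $\langle v,Z\rangle$ is
$\sigma$-sub-Gaussian for every unit vector $v$. For each $s$, with probability
at least $1-e^{-s}$,
\[
\norm Z_{(s)}\le6\sigma\sqrt{s\log(en/s)}.
\]
\end{lemma}

\begin{proof}
Take a $1/2$-net of the unit sphere of each $s$-dimensional coordinate
subspace. These nets can be chosen with at most $(5en/s)^s$ points in total,
and $\norm Z_{(s)}$ is at most twice the maximum of $\langle v,Z\rangle$ over
them. Apply a union bound at level $\sigma u$, where
$u^2=2s\log(5e^2n/s)\le8s\log(en/s)$.
\end{proof}

\section{Block rotations and amplification}\label{sec:amplify}

In this section $b\le n$ are powers of two, $J=n/b$, and $\ell=\log(en)$. Split
the coordinates into $J$ consecutive blocks of size $b$. For $x\in\R^n$, let
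$x_{[j]}\in\R^n$ agree with $x$ on block $j$ and vanish elsewhere.

Let $g$ be a standard Gaussian vector in $\R^n$. For a fixed unit vector
$\lambda\in\R^J$, every coordinate of $H\sum_j\lambda_jg_{[j]}$ has variance
$b/n$, so the norm $\norm\cdot_{(s)}$ of this vector is typically
$O(\sqrt b\,\rho(s))$. We need this bound uniformly in $\lambda$. Treating the
dyadic levels of $\lambda$ separately would multiply it by $\sqrt\ell$.
Instead, we reveal the levels in decreasing order and replace the unrevealed
ones by Gaussian smoothing. The logarithms then appear only in an additive
term.

\begin{lemma}\label{lem:uniform}
For every $1\le s\le n$,
\[
\E\sup_{\norm\lambda_2\le1}
\Bigl\lVert H\sum_{j=1}^J\lambda_jg_{[j]}\Bigr\rVert_{(s)}
\le C\sqrt b\,\rho(s)+C\ell^{3/2}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: Dyadic weights.} Let $I\ge0$ be the least integer with
$4^I\ge J$, and set
\[
\Omega=\bigl\{\omega\in\R^J:\ |\omega_j|\in\{1,2^{-1},\dots,2^{-I}\}
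\text{ for all }j,\ \norm\omega_2^2\le5\bigr\}.
\]
If $\norm\lambda_2\le1$, round each $|\lambda_j|$ up to the nearest allowed
value $\omega_j$. Then $\omega_j^2\le4\lambda_j^2+4^{-I}$, so every vector
$(\pm\omega_j)_j$ lies in $\Omega$, and $\lambda$ is a convex combination of
these vectors. It therefore suffices to bound the maximum over $\Omega$.

For $\omega\in\Omega$ and $-1\le i\le I$, let $\omega^{(i)}$ be obtained from
$\omega$ by setting the entries of modulus less than $2^{-i}$ to zero. Thus
$\omega^{(-1)}=0$ and $\omega^{(I)}=\omega$. Put
\[
y^{(i)}=H\sum_j\omega^{(i)}_jg_{[j]},\qquad
\sigma_i^2=\frac bn\bigl(5-\norm{\omega^{(i)}}_2^2\bigr).
\]
The increment $y^{(i)}-y^{(i-1)}$ involves only the blocks with
$|\omega_j|=2^{-i}$, so it is independent of $y^{(i-1)}$. Since all entries of
$H$ have modulus $n^{-1/2}$, each coordinate of the increment is a centered
Gaussian of variance exactly $\sigma_{i-1}^2-\sigma_i^2$.

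\medskip\noindent\emph{Step 2: A smoothed potential.} Let
$\theta=\sigma_{-1}\sqrt{2\log(en/s)}$ and let $\gamma$ be a standard normal
variable. For $y\in\R^n$ and $\sigma\ge0$, define
\[
F(y,\sigma)=\Bigl(\sum_{l=1}^n\E_\gamma
\bigl(|y_l+\sigma\gamma|-\theta\bigr)_+^2\Bigr)^{1/2}.
\]
By the triangle inequality in $L^2$, the function $F(\cdot,\sigma)$ is
$1$-Lipschitz. By Jensen's inequality, $F(y,0)\le F(y,\sigma)$. Hence
\begin{equation}\label{eq:F}
\norm y_{(s)}\le\theta\sqrt s+F(y,0)\le\theta\sqrt s+F(y,\sigma).
\end{equation}
Write $F_i(\omega)=F(y^{(i)},\sigma_i)$. For $a\ge0$, shifting the Gaussian
density gives $\E(|\gamma|-a)_+^2\le e^{-a^2/2}$. Therefore
$F_{-1}(\omega)\le\sigma_{-1}\sqrt s$, and
\begin{equation}\label{eq:start}
\theta\sqrt s+F_{-1}(\omega)\le C\sqrt b\,\rho(s).
\end{equation}

\medskip\noindent\emph{Step 3: The increments.} Fix $0\le i\le I$ and
$\omega\in\Omega$. Since $F^2$ is a sum over coordinates, its expectation
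depends only on the one-dimensional marginals computed in Step~1. Thus
\[
\E\bigl[F_i(\omega)^2\mid y^{(i-1)}\bigr]=F_{i-1}(\omega)^2,
\]
and so $\E[F_i(\omega)\mid y^{(i-1)}]\le F_{i-1}(\omega)$. Given $y^{(i-1)}$,
the quantity $F_i(\omega)$ is a $2^{-i}$-Lipschitz function of the newly
revealed coordinates of $g$. Gaussian concentration yields
\[
\Pp\bigl\{F_i(\omega)-F_{i-1}(\omega)>2^{-i}u\bigr\}\le e^{-u^2/2}
\qquad\text{for }u\ge0.
\]
This difference depends on $\omega$ only through $\omega^{(i)}$, which has at
most $5\cdot4^i$ nonzero entries. The number of possible vectors $\omega^{(i)}$
is at most $(1+2J(I+1))^{5\cdot4^i}\le\exp(C4^i\ell)$. A union bound and
integration of the tail give
\[
\E\max_{\omega\in\Omega}\bigl(F_i(\omega)-F_{i-1}(\omega)\bigr)_+
\le C2^{-i}\sqrt{4^i\ell}=C\sqrt\ell.
\]
Sum over the $I+1\le C\ell$ values of $i$, and use \eqref{eq:start} together
with \eqref{eq:F} for $y=y^{(I)}$ and $\sigma=\sigma_I$.
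\end{proof}

Now let $R_1,\dots,R_J\in O(b)$ be independent $K$-sub-Gaussian rotations, let
$\xi$ be an independent Rademacher vector, and set
\begin{equation}\label{eq:G}
R=R_1\oplus\dots\oplus R_J,\qquad G=HRD_\xi H.
\end{equation}
We prove one estimate for large $s$ and one for small $s$.

\begin{proposition}\label{prop:two}
For every $1\le s\le n$,
\begin{align}
\E\norm G_{(s)}&\le CK\bigl(\rho(s)+b^{-1/2}\ell^{3/2}\bigr),\label{eq:large}\\
\E\norm G_{(s)}&\le C\ell^2\sqrt{bs/n}.\label{eq:small}
\end{align}
\end{proposition}

\begin{proof}
For \eqref{eq:large} we use a blockwise version of the comparison behind
Chevet's inequality. Condition on $\xi$. The blocks of $\widetilde R=RD_\xi$
are again independent $K$-sub-Gaussian rotations. For $s$-sparse unit vectors
$x,y$, put
\[
u_j=(Hy)_{[j]},\qquad v_j=(Hx)_{[j]},\qquad z_j=(u_j,v_j).
\]
Then $\norm G_{(s)}$ is the supremum of the centered process
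$Z_{x,y}=\langle y,Gx\rangle=\sum_j\langle u_j,\widetilde Rv_j\rangle$.

Use primes for a second pair $(x',y')$. The $j$th term of $Z_{x,y}-Z_{x',y'}$
is
\[
\langle u_j-u_j',\widetilde Rv_j\rangle+
\langle u_j',\widetilde R(v_j-v_j')\rangle,
\]
which is sub-Gaussian with parameter
$Kb^{-1/2}(\norm{z_j}_2+\norm{z_j'}_2)\norm{z_j-z_j'}_2$. Let
$\psi(z)=\norm z_2\,z$. For all vectors $z,z'$,
\[
\langle\psi(z)-\psi(z'),z-z'\rangle
=\frac{\norm z_2+\norm{z'}_2}2
\Bigl(\norm{z-z'}_2^2+\bigl(\norm z_2-\norm{z'}_2\bigr)^2\Bigr).
\]
By Cauchy--Schwarz, the parameter above is therefore at most
$2Kb^{-1/2}\norm{\psi(z_j)-\psi(z_j')}_2$. The terms are independent, so
Lemma~\ref{lem:tal}(a) applies with $\varphi(x,y)=2Kb^{-1/2}(\psi(z_j))_j$.
With independent standard Gaussian vectors $g,g'$, it gives
\[
\E_R\norm G_{(s)}\le\frac{CK}{\sqrt b}\,\E\sup_{x,y}
\Bigl[\Bigl\langle y,H\sum_j\norm{z_j}_2\,g_{[j]}\Bigr\rangle
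+\Bigl\langle x,H\sum_j\norm{z_j}_2\,g'_{[j]}\Bigr\rangle\Bigr].
\]
Since $\sum_j\norm{z_j}_2^2=2$, Lemma~\ref{lem:uniform} bounds both terms and
proves \eqref{eq:large}.

The bound \eqref{eq:small} is trivial if $2s>n$. Otherwise condition on $R$ and
set $Y_i=(HRe_i,He_i)\in\R^{2n}$. The unit vector $Re_i$ is $b$-sparse, so
$\norm{Y_i}_\infty\le\sqrt{b/n}$. The vectors $Y_i$ are orthogonal and have
squared norm $2$, so $\norm{\sum_iY_iY_i^\T}=2$. Finally, $G$ is the upper right
block of $\sum_i\xi_iY_iY_i^\T$. Apply Lemma~\ref{lem:RV} with $r=2s$.
\end{proof}

The following parameter plays the role of coherence at all scales at once.

\begin{definition}
For $G\in O(n)$, set
\[
\Lambda(G)=\max_{1\le s\le n}\Bigl(\frac ns\Bigr)^{1/5}\norm G_{(s)}.
\]
\end{definition}

Taking $s=n$ shows that $\Lambda(G)\ge1$.

\begin{corollary}\label{cor:amplify}
If $b\ge\ell^{40}$, the matrix \eqref{eq:G} satisfies $\E\Lambda(G)\le C_0K$
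for a universal constant $C_0$.
\end{corollary}

\begin{proof}
Write $p=s/n$, and note that $\ell^2\le b^{0.06}$. If $p\ge b^{-2}$, then
$b^{-1/2}\ell^{3/2}\le b^{-0.44}\le p^{0.22}$ and $\rho(s)\le Cp^{0.22}$. If
$p<b^{-2}$, then $\ell^2\sqrt{bp}\le b^{0.56}p^{1/2}\le p^{0.22}$. In both
cases Proposition~\ref{prop:two} gives $\E\norm G_{(s)}\le CKp^{0.22}$. Since
$\norm G_{(s)}$ is nondecreasing in $s$,
\[
\E\Lambda(G)\le2\sum_{i=0}^{\log_2n}2^{i/5}\,\E\norm G_{(2^{-i}n)}
\le CK\sum_{i\ge0}2^{-0.02i}.\qedhere
\]
\end{proof}

\section{Fast sub-Gaussian rotations}\label{sec:rotation}

\subsection{From amplification to bilinear concentration}

In this subsection $G\in O(n)$ is deterministic. For an integer $1\le k\le n$,
call $x\in\R^n$ \emph{$(M,a,k)$-spread} if
\[
\norm x_{(s)}\le M(s/n)^a\qquad\text{for all integers }k\le s\le n.
\]
Every unit vector is $(1,0,k)$-spread. One round of random signs followed by $G$
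improves the exponent $a$. The idea of iterating such rounds goes back to
\cite{AL09}, and the splitting into large and small coordinates is as in
\cite{AL13,KW}.

\begin{lemma}\label{lem:round}
Let $x$ be $(M,a,k)$-spread, where $0\le a\le1/2$. With probability at least
$1-2e^{-k}$, the vector $GD_\xi x$ is
$\bigl(C\Lambda(G)M,\ \tfrac23a+\tfrac2{15},\ k\bigr)$-spread.
\end{lemma}

\begin{proof}
Fix $k\le s\le n$, and put $p=s/n$ and $r=\lceil np^{2/3}\rceil$. Then
$s\le r\le n$ and $r\le2np^{2/3}$. Write $x=x'+x''$, where $x'$ contains the
$r$ largest coordinates of $x$ in absolute value. We have
\[
\norm{x'}_2\le2Mp^{2a/3},\qquad\norm{x''}_\infty\le\norm{x'}_2/\sqrt r.
\]
For every choice of signs,
\[
\norm{GD_\xi x'}_{(s)}\le\norm G_{(r)}\norm{x'}_2
\le2\Lambda(G)\,p^{2/15}\norm{x'}_2.
\]
For a unit vector $v$, the sum
$\langle v,GD_\xi x''\rangle=\sum_i\xi_ix''_i(G^\T v)_i$ is
$\norm{x''}_\infty$-sub-Gaussian. By Lemma~\ref{lem:top}, with probability at
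least $1-e^{-s}$,
\[
\norm{GD_\xi x''}_{(s)}\le6p^{1/6}\sqrt{\log(e/p)}\,\norm{x'}_2
\le Cp^{2/15}\norm{x'}_2.
\]
Add the two estimates and use $\sum_{s\ge k}e^{-s}\le2e^{-k}$.
\end{proof}

Three rounds bring the exponent above $1/4$, which is enough to control fourth
moments.

\begin{proposition}\label{prop:six}
Let $D_1,\dots,D_7$ be independent Rademacher diagonals. Then
\[
U=(D_7G^\T D_6G^\T D_5G^\T)\,D_4\,(GD_3GD_2GD_1)
\]
is a $C\Lambda(G)^6$-sub-Gaussian rotation.
\end{proposition}

\begin{proof}
Fix unit vectors $u,v$ and an integer $1\le k\le n$. Set
\[
y=GD_5GD_6GD_7u,\qquad z=GD_3GD_2GD_1v.
\]
Then $\langle u,Uv\rangle=\sum_i\xi_iy_iz_i$, where $D_4=D_\xi$. Starting from
$0$, Lemma~\ref{lem:round} produces the exponents $2/15$, $2/9$, and
$a=38/135$. Hence, with probability at least $1-12e^{-k}$, both $y$ and $z$ are
$(M,a,k)$-spread with $M=C\Lambda(G)^3\ge1$. Condition on such $y$ and $z$.

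Let $S$ be the union of the positions of the $k$ largest coordinates of $y$ and
those of $z$, in absolute value. Since $|S|\le2k$ and $2a>1/2$,
\[
\sum_{i\in S}|y_iz_i|\le2\norm y_{(k)}\norm z_{(k)}\le2M^2\sqrt{k/n}.
\]
For $s>k$, the $s$th largest absolute value of a coordinate of $y$ is at most
$\norm y_{(s)}/\sqrt s$. Since $4a-1=17/135>1/8$,
\[
\sum_{i\notin S}y_i^4\le M^4n^{-4a}\sum_{s=1}^ns^{4a-2}
\le\frac{M^4}{(4a-1)n}\le\frac{8M^4}n.
\]
The same holds for $z$, so $\sum_{i\notin S}y_i^2z_i^2\le8M^4/n$. By
Hoeffding's inequality, $|\sum_{i\notin S}\xi_iy_iz_i|$ exceeds
$4M^2\sqrt{k/n}$ with probability at most $2e^{-k}$. Altogether,
\[
\Pp\bigl\{|\langle u,Uv\rangle|>6M^2\sqrt{k/n}\bigr\}\le14e^{-k}.
\]
This also holds for $k>n$, because $|\langle u,Uv\rangle|\le1$. The variable
$\langle u,Uv\rangle$ is symmetric, and is therefore
$CM^2n^{-1/2}$-sub-Gaussian.
\end{proof}

\subsection{The construction}

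\begin{proof}[Proof of Theorem~\ref{thm:rotation}]
For a power of two $n$, let $\beta(n)$ be the smaller of $n$ and the least power
of two that is at least $\log^{40}(en)$. We first prove the following claim.

\smallskip
\emph{If $O(\beta(n))$ carries a $K$-sub-Gaussian rotation whose realizations
have cost at most $L$, then $O(n)$ carries a $CK^6$-sub-Gaussian rotation whose
realizations have cost at most $C(L+\sqrt{\log(2n)})$.}
\smallskip

There is nothing to prove if $\beta(n)=n$. Otherwise form the matrix
\eqref{eq:G} with $b=\beta(n)$, using independent copies of the given rotation.
By Corollary~\ref{cor:amplify} and Markov's inequality,
\begin{equation}\label{eq:good}
\Pp\{\Lambda(G)\le200C_0K\}\ge0.995.
\end{equation}
Fix a realization of $G$ in this event. By Theorem~\ref{thm:AY} and
\eqref{eq:sum}, $\cost(G)\le C\sqrt{\log(2n)}+2L+1$. The matrix $U$ of
Proposition~\ref{prop:six} has cost at most $6\cost(G)+7$, which proves the
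claim.

Now set $b_1=\beta(n)$ and $b_2=\beta(b_1)$. A Haar matrix in $O(b_2)$ is a
$1$-sub-Gaussian rotation of cost at most
\[
b_2\le C\bigl(\log\log(16n)\bigr)^{40}\le C\sqrt{\log(2n)}.
\]
Apply the claim twice, first to pass from $b_2$ to $b_1$ and then from $b_1$
to $n$.
\end{proof}

\begin{remark}
The proof fixes at most two matrices $G$, and neither depends on the vectors to
be embedded. By \eqref{eq:good}, drawing them at random succeeds with
probability at least $0.99$. After this choice, the only randomness in $U$
consists of $7n$ independent signs, provided $n$ exceeds a universal constant.
\end{remark}

\section{Finite-set embeddings from sub-Gaussian rotations}\label{sec:finite}

To reduce the dimension, we cut the input into pieces, rotate the pieces
independently, and add them.

\begin{proposition}\label{prop:mart}
Let $U_1,\dots,U_r\in O(n)$ be independent $K$-sub-Gaussian rotations, and let
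$x_1,\dots,x_r\in\R^n$ satisfy $\sum_j\norm{x_j}_2^2=1$. For every $h>0$,
\[
\Pp\Bigl\{\Bigl|\,\Bigl\lVert\sum_{j=1}^rU_jx_j\Bigr\rVert_2^2-1\Bigr|\ge h\Bigr\}
\le2\exp\Bigl(-\frac{nh^2}{8K^2(1+h)}\Bigr).
\]
\end{proposition}

\begin{proof}
Let $S_j=\sum_{i\le j}U_ix_i$ and
$Z_j=\norm{S_j}_2^2-\sum_{i\le j}\norm{x_i}_2^2$. Since $U_j$ is orthogonal,
\[
Z_j-Z_{j-1}=2\langle S_{j-1},U_jx_j\rangle.
\]
Given $U_1,\dots,U_{j-1}$, this increment is sub-Gaussian with parameter
$2K\norm{S_{j-1}}_2\norm{x_j}_2/\sqrt n$. Let $\nu$ be the first index with
$|Z_\nu|\ge h$, and let $\nu=r$ if there is none. The event $\{\nu\ge j\}$ is
determined by $U_1,\dots,U_{j-1}$, and on it $\norm{S_{j-1}}_2^2\le1+h$.
Successive conditioning therefore shows that
\[
Z_\nu=\sum_{j=1}^r\mathbf 1_{\{\nu\ge j\}}(Z_j-Z_{j-1})
\]
is $2K\sqrt{(1+h)/n}$-sub-Gaussian. Finally, $|Z_r|\ge h$ implies
$|Z_\nu|\ge h$.
\end{proof}

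\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n$ be the power of two with $m/2<n\le m$, and let $r=\lceil d/n\rceil$, so
that $rn\le2d$. Pad $x\in\R^d$ with zeros and write it as $(x_1,\dots,x_r)$ with
$x_j\in\R^n$. Take independent copies $U_1,\dots,U_r$ of the rotation in
Theorem~\ref{thm:rotation}, and define
\[
\Phi x=\sum_{j=1}^rU_jx_j\in\R^n\subseteq\R^m.
\]
This map is $U_1\oplus\dots\oplus U_r$ followed by a matrix with $rn$ nonzero
entries, so part (1) follows from \eqref{eq:sum}.

Apply Proposition~\ref{prop:mart} with $h=\max\{t,t^2\}$, for which
$h^2/(1+h)\ge t^2/2$. For unit vectors $x$ this gives
\begin{equation}\label{eq:quad}
\Pp\bigl\{\bigl|\norm{\Phi x}_2^2-1\bigr|\ge\max\{t,t^2\}\bigr\}
\le2e^{-cmt^2},\qquad c=\frac1{32K^2}.
\end{equation}
If $z\ge0$ and $|z-1|\ge t$, then $|z^2-1|\ge\max\{t,t^2\}$. Hence
\eqref{eq:quad} implies \eqref{eq:main}.
\end{proof}

\section{Extensions to infinite sets}\label{sec:infinite}

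\subsection{Arbitrary sets}

Because \eqref{eq:quad} holds for every $t$, it can be used at all scales of a
chaining argument, and no structure on the set is needed. We split the chain
into two ranges, as in \cite{KM,ORS}.

\begin{proof}[Proof of Theorem~\ref{thm:gordon}]
By exhausting a countable dense subset of $X$, we may assume that $X$ is finite.
Take the sets $X_j$ of Lemma~\ref{lem:tal}(b), and let $x_j$ be a point of $X_j$
nearest to $x\in X$. Then $x_j=x$ for large $j$, and
\begin{equation}\label{eq:chain}
\sum_{j\ge1}2^{j/2}\norm{x_j-x_{j-1}}_2\le Cw(X).
\end{equation}

Put $A=\Phi^\T\Phi-I_d$ and $t_j=C_12^{j/2}/\sqrt m$. Let $E$ be a subspace of
dimension at most two, with orthogonal projection $P_E$. Its unit sphere has a
$1/4$-net of at most $81$ points, and $\norm{P_EAP_E}$ is at most twice the
maximum of $|\langle Av,v\rangle|$ over this net. By \eqref{eq:quad}, the bound
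\begin{equation}\label{eq:plane}
\norm{P_EAP_E}\le2\max\{t_j,t_j^2\}
\end{equation}
fails with probability at most $162\exp(-cC_1^22^j)$. At most $4^{2^j}$
subspaces are spanned by a point of $X_j$ and a point of $X_{j-1}$. If $C_1$ is
large enough, \eqref{eq:plane} holds for all of them with probability at least
$1-e^{-2^j}$.

Let $j_0\ge1$ be the least integer with $2^{j_0}\ge\log(2/\eta)$. With
probability at least $1-\eta$, the preceding events hold for all $j\ge j_0$;
assume that they do. Let $j_1$ be the largest integer with $t_{j_1}\le1$. The
hypothesis on $m$ ensures that $j_1\ge j_0$.

First, $|\langle Ax_{j_0},x_{j_0}\rangle|\le2t_{j_0}$. For $j_0<j\le j_1$,
\[
\bigl|\langle Ax_j,x_j\rangle-\langle Ax_{j-1},x_{j-1}\rangle\bigr|
=\bigl|\langle A(x_j-x_{j-1}),x_j+x_{j-1}\rangle\bigr|
\le4t_j\norm{x_j-x_{j-1}}_2.
\]
For $j>j_1$, \eqref{eq:plane} gives
$\norm{\Phi(x_j-x_{j-1})}_2\le2t_j\norm{x_j-x_{j-1}}_2$. Since
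$|\norm{\Phi x_{j_1}}_2-1|\le|\langle Ax_{j_1},x_{j_1}\rangle|$, we conclude
from \eqref{eq:chain} that
\[
\bigl|\norm{\Phi x}_2-1\bigr|
\le2t_{j_0}+4\sum_{j>j_0}t_j\norm{x_j-x_{j-1}}_2
\le C\,\frac{\sqrt{\log(1/\eta)}+w(X)}{\sqrt m}.
\]
This is at most $\eps$ when the constant in the hypothesis is large enough.
\end{proof}

\subsection{Applications}

Let $\delta_s(\Phi)$ be the supremum of $|\norm{\Phi x}_2^2-1|$ over $s$-sparse
unit vectors. The standard estimates for Gaussian widths (see \cite{Ve}) give
the following for the three models of \cite[Section~5]{Ch}, now without an
admissibility condition.

\begin{corollary}
Let $0<\eps<1$ and $0<\eta<1/2$, and let
$C\eps^{-2}(W+\log(1/\eta))\le m\le d$. In each of the following cases, with
probability at least $1-\eta$, the matrix of Theorem~\ref{thm:main} satisfies
$|\norm{\Phi x}_2^2-\norm x_2^2|\le\eps\norm x_2^2$ for all $x$ in the model.
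\begin{enumerate}
\item The $s$-sparse vectors, with $W=s\log(ed/s)$. That is,
$\delta_s(\Phi)\le\eps$.
\item The $n_1\times n_2$ matrices of rank at most $r$, with $d=n_1n_2$ and
$W=r(n_1+n_2)$.
\item A union of $q$ subspaces of dimension at most $r$, with $W=r+\log q$.
\end{enumerate}
\end{corollary}

\section{A limitation for factors of bounded norm}\label{sec:limit}

We finish with a lower bound on the number of factors. It combines two classical
ideas: deleting a few vertices of a circuit to leave a sparse matrix
\cite{Va}, and comparing the trace of a Gram matrix with its Frobenius norm
\cite{Al}. Lower bounds in other restricted models appear in \cite{Ai,FHL}.

\begin{theorem}\label{thm:lower}
Let $m\le d/32$, $2\le s\le d$, and $0<\delta\le1/2$. Let
$\Phi\in\R^{m\times d}$ satisfy $\delta_s(\Phi)\le\delta$. Suppose that
\[
\Phi=\sqrt{d/m}\;M_L\cdots M_1,
\]
where each $M_i$ has norm at most $B\ge1$ and at most $qd$ nonzero entries, with
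$q\ge1$. Then
\[
2L\log\Bigl(4Lq\,(d/m)^2B^{4L}\Bigr)\ge\log\frac s{\delta^2}.
\]
\end{theorem}

\begin{proof}
Set $\kappa=(d/m)B^{2L}$ and $t=4Lq\kappa^2$. In each $M_i$, replace by zero
every row and every column with more than $t$ nonzero entries. This does not
increase the norm, and it changes $M_i$ by a matrix of rank at most $2qd/t$. Let
$\Phi'$ be the resulting product, with the same scalar factor. Put
$\Gamma=\Phi^\T\Phi$ and $\Gamma'=\Phi'^\T\Phi'$.

Both matrices are positive semidefinite with norm at most $\kappa$, and their
difference has rank at most $4Lqd/t=d/\kappa^2$. Hence
$\norm{\Gamma-\Gamma'}_F^2\le d$. In particular, the squares of the entries of
$\Gamma$ outside the support of $\Gamma'$ sum to at most $d$.

Each row of $\Gamma'$ has at most $t^{2L}$ nonzero entries. Since
$\delta_s(\Phi)\le\delta$, we have $1/2\le\Gamma_{ii}\le3/2$, and the squares of
any $s-1$ off-diagonal entries in a row of $\Gamma$ sum to at most $\delta^2$.
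Therefore
\[
\norm\Gamma_F^2\le d+d\Bigl(\frac94+\delta^2\Bigl(1+\frac{2t^{2L}}s\Bigr)\Bigr)
\le d\Bigl(\frac72+\frac{2\delta^2t^{2L}}s\Bigr).
\]
On the other hand, $\Gamma$ has rank at most $m$, so
$\norm\Gamma_F^2\ge(\operatorname{tr}\Gamma)^2/m\ge8d$. Comparing the two bounds
gives $t^{2L}\ge s/\delta^2$.
\end{proof}

Suppose that $m\le d/32$ and $m\asymp d$. A linear embedding of the $2d+1$
points $0,\pm e_1,\dots,\pm e_d$ with $m=O(\eps^{-2}\log d)$ rows has
$\delta_2(\Phi)=O(\sqrt{(\log d)/d})$, so the right-hand side in
Theorem~\ref{thm:lower} is at least $c\log d$. If $B=O(1)$, it follows that
$L=\Omega(\sqrt{\log d})$, even when $q$ is as large as $2^{\sqrt{\log d}}$. If
$B=1$ and $q$ is polylogarithmic, it follows that
$L=\Omega(\log d/\log\log d)$. Thus no product of sparse orthogonal rounds
followed by coordinate sampling, such as the parallel walks of \cite{Ch}, can
attain the number of factors in Theorem~\ref{thm:main}.

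\end{document}
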